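\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Buffon's needle in a fixed direction: an effective rationality theorem for self-similar Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S_\infty$ be the planar set generated by $L$ homotheties of ratio $1/L$ with non-collinear centres, and let $S_n$ be its $L^{-n}$-neighbourhood. We estimate the lengths of the projections of $S_n$ one direction at a time. We show that a projection can be long only if its digits are very close to rationals with a small common denominator. This makes a theorem of Kenyon and Lagarias--Wang quantitative. It follows that in every Diophantine direction the length is $O(n^{-c/(\log\log n)^4})$. For all rational product sets, and for all sets with $L\leq 4$, it is $O(n^{-c})$. The same bounds hold for the Favard length. In particular, the power law holds for every rational product Cantor set, which settles a problem left open by Bond, {\L}aba and Volberg.
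\end{abstract}

\section{Introduction}

Write $\proj_\theta(z)=\mathrm{Re}(e^{-i\theta}z)$. For a compact set $S\subset\cc$, the chance that Buffon's needle hits $S$ is proportional to the \textbf{Favard length}
$$\Fav(S)=\frac1\pi\int_0^\pi|\proj_\theta S|\,d\theta .$$
Fix non-collinear points $z_1,\dots,z_L\in\cc$, which we call the centres. Let $S_\infty$ be the attractor of the maps $z\mapsto z/L+z_j$, and let $S_n$ be its $L^{-n}$-neighbourhood. Besicovitch's projection theorem gives $|\proj_\theta S_n|\to0$ for almost every $\theta$. The problem is to say how fast, and for which $\theta$.

Most of the work has been on the average. After the first explicit bound of Peres and Solomyak \cite{PS}, a power law $\Fav(S_n)\lesssim n^{-c}$ was obtained by Nazarov, Peres and Volberg \cite{NPV} for the 4-corner set. Bond and Volberg \cite{BV} proved it for $L=3$, and {\L}aba and Zhai \cite{LZ} for rational product sets having a projection of positive length. Bond, {\L}aba and Volberg \cite{BLV} proved it for $L=4$, and obtained $n^{-c/\log\log n}$ for rational products with at most 6 digits in each factor. {\L}aba and Marshall \cite{LM} raised 6 to 10; see also \cite{Mar}. For arbitrary centres, the best bound we know of is $e^{-c\sqrt{\log n}}$ \cite{BV}.

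From below, $\Fav(S_n)\gtrsim 1/n$ under the open set condition \cite{Mat}. For the 4-corner set one has $\Fav(S_n)\gtrsim(\log n)/n$ \cite{BaV}, and Marshall and Uriarte-Tuero \cite{MU} have just matched this up to a power of $\log n$.

These upper bounds come from averaging in $\theta$, and they say nothing about a given direction. There, the basic result is qualitative. Kenyon \cite{K} (for $L=3$) and Lagarias and Wang \cite{LW} proved that $|\proj_\theta S_\infty|>0$ forces the projected centres to be rational up to an affine map. Hochman \cite{H} determined the dimension of many individual projections. We are not aware of a published rate of decay in any specific irrational direction, even for the 4-corner set and slope $\sqrt2$. (For some systems with irrational rotations, rates in all directions are known \cite{JMMR}.)

A \textbf{digit set} will mean a list $D=(d_1,\dots,d_L)$ of points of $[0,1]$ that includes $0$ and $1$. Repetitions are allowed. Put
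$$E_0=[0,1],\qquad E_{n+1}=E_{n+1}(D)=L^{-1}(E_n+D).$$
We write $\|x\|$ for the distance from $x$ to $\zz$, and $e(x)=e^{2\pi ix}$. Our first theorem applies to all digit sets.

\begin{theorem}\label{general}
For all $L\geq2$ and $\tau\geq1$ there are $\epsilon,C>0$ with the following property. Let $D$ be a digit set and let $Q\geq C$. If
$$|E_n(D)|\geq Q^{-\epsilon}\quad\text{for some }n\geq Q^{C(\log\log Q)^4},$$
then there is an integer $q$ such that
\begin{equation}\label{approx}
1\leq q\leq Q,\qquad \|qd\|\leq Q^{-\tau}\ \text{ for all }d\in D.
\end{equation}
\end{theorem}

With $\tau=3$ and $Q\to\infty$, this recovers the rationality theorem of \cite{LW} for these sets. For the following class we remove the iterated logarithm, and we identify the rational points that can occur.

\begin{definition}
A set $\cA\subset\zz^l$ with $L$ elements is \textbf{tame} if the zero set of $\phi_\cA(x)=L^{-1}\sum_{v\in\cA}e(v\cdot x)$ in $\TT^l=\rr^l/\zz^l$ is a finite union of cosets of closed subgroups.
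\end{definition}

Every product $A\times B\subset\zz^2$ is tame, since its zero set consists of horizontal and vertical circles. So is every product with more factors. The set consisting of $0$ and the standard basis of $\zz^{L-1}$ is tame for $L\leq4$, because three unit vectors with sum zero are equally spaced and four form two antipodal pairs. Thus any configuration of at most four points is an affine image of a tame set.

For a list $D$ of $L$ real numbers, let
$$\phi_D(\xi)=\frac1L\sum_{d\in D}e(d\xi),\qquad P_D(\xi)=\prod_{k=1}^\infty\phi_D(L^{-k}\xi).$$
A list $D^*$ of $L$ integers is a \textbf{tile digit set} if $P_{D^*}(m)=0$ for all nonzero integers $m$. This is Kenyon's criterion; see \cite{LLR}. It says that the self-similar measure with digits $D^*$ is Lebesgue measure modulo 1, so that its support has positive length.

\begin{theorem}\label{tame}
Let $\cA$ be tame and let $\tau\geq1$. There are $\epsilon,C>0$ with the following property. Let the digit set $D$ be an affine image of $\cA$, and let $Q\geq C$. If
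$$|E_n(D)|\geq Q^{-\epsilon}\quad\text{for some }n\geq Q^{C},$$
then \eqref{approx} holds for some integer $q$, and the integers nearest to the numbers $qd$ form a tile digit set.
\end{theorem}

We return to the plane. Let $D_\theta$ be the digit set obtained by translating and rescaling the numbers $\proj_\theta z_j$. Call $\theta$ \textbf{Diophantine} if $\max_{d\in D_\theta}\|qd\|\geq cq^{-\tau}$ for some $c,\tau>0$ and all integers $q\geq1$.

\begin{corollary}\label{planar}
Let $\psi(n)=n^{-1}$ if the centres are an affine image of a tame set, and $\psi(n)=n^{-1/(\log\log n)^4}$ otherwise. The following hold for $n\geq3$, with exponents $c>0$ and constants independent of $n$.
\begin{itemize}
\item[(i)] $|\proj_\theta S_n|\lesssim\psi(n)^c$ for each Diophantine $\theta$. The other directions form a set of Hausdorff dimension $0$. If the centres are rational, $\theta$ is Diophantine whenever $\tan\theta$ is irrational and not a Liouville number.
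\item[(ii)] If a measure $\omega$ satisfies $\omega(I)\lesssim|I|^\sigma$ for some $\sigma>0$ and all arcs $I$, then $\int|\proj_\theta S_n|\,d\omega(\theta)\lesssim\psi(n)^c$. In particular, $\Fav(S_n)\lesssim\psi(n)^c$.
\item[(iii)] If the centres form a tame subset of $\zz^2$, then either some projection of $S_\infty$ has positive length, or $\sup_\theta|\proj_\theta S_n|\lesssim n^{-c}$.
\end{itemize}
\end{corollary}

For rational product sets, part (ii) removes both the arithmetic hypotheses and the $\log\log n$ from \cite{BLV,LM}. The uniform bound in (iii) holds, for instance, for $\{0,3,4,8,9\}^2$, the model difficult case of \cite{BLV}; see Section \ref{tiling}.

Part (i) needs some Diophantine condition. For the 4-corner set, the directions with $|\proj_\theta S_\infty|>0$ are dense, since $\{0,u,v,u+v\}$ is a complete residue system modulo 4 when $u$ is odd and $v\equiv2\pmod 4$. Also, $|\proj_\theta S_n|$ is continuous in $\theta$. By Baire's theorem, any prescribed rate of decay fails on a residual set of directions.

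Here is the plan of the proof. If $E_n$ is large, we find a point set of controlled density whose diffraction measure $\nu$ lives almost entirely where $P_D$ is tiny. This is an approximate form of the Fourier criterion for tiling used in \cite{LW}. Suppose we knew that $P_D$ can be tiny only when one of its factors is. Then $\nu$ would have many sharp peaks. A peak at $\xi$ forces the vector $\xi D$ to have a sparse expansion in base $L$, and two peaks with the same expansion give the denominator $q$. The count of expansions is borrowed from the Erd\H os--Kahane argument (see \cite{PSS}).

The obstacle, isolated in \cite{BLV}, is that many factors may be small together. We follow \cite{BLV} in applying Salem's positivity argument, brought to this subject in \cite{NPV}, on a difference set $\Gamma-\Gamma$. The new point is the choice of $\Gamma$. We impose one condition on a long block of scales, instead of one on each scale. Avoiding a zero on $H$ consecutive scales then reduces the density of $\Gamma$ by a factor $O(H)$, rather than by a factor exponential in $H$. No information about cyclotomic divisors or linear forms in logarithms is needed. For general digits the zero set is too large to avoid in this way. We show instead, by a determinant argument in the spirit of Bombieri and Pila \cite{BP}, that \textbf{clusters} of small factors come from a small set, and we avoid that.

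We do not compute the exponents, and for the 4-corner set our Favard length bound is much weaker than that of \cite{MU}. We have not been able to remove the factor $(\log\log Q)^4$ from Theorem \ref{general}, or to prove the tiling conclusion in that generality.

\section{Preliminary reductions}

Constants may depend on $L$, on $\cA$ when it is present, and on parameters that have been fixed. They never depend on $D$. We write $\phi=\phi_D$, $P=P_D$ and $\widehat f(\xi)=\int f(x)e(x\xi)\,dx$.

\subsection{From digit sets to planar sets}

We deduce Corollary \ref{planar} from the two theorems. The diameter $w$ of $\{\proj_\theta z_j\}$ is comparable to 1, and $\proj_\theta S_\infty$ is a translate of $Lw\bigcap_nE_n(D_\theta)$. Hence $|\proj_\theta S_n|\lesssim|E_n(D_\theta)|$. Given $\tau$ and a large $n$, we may apply the relevant theorem with $Q=\psi(n)^{-1/C}$. Thus either $|\proj_\theta S_n|\lesssim Q^{-\epsilon}$, or $D_\theta$ satisfies \eqref{approx}. For Diophantine $\theta$, the second case is impossible once $\tau$ and $n$ are large.

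Label the centres so that $z_1,z_2,z_3$ are not collinear. The vector
$$\big(\proj_\theta(z_2-z_1),\ \proj_\theta(z_3-z_1)\big)$$
is the image of $(\cos\theta,\sin\theta)$ under a fixed invertible linear map. If \eqref{approx} holds, it makes an angle $O(Q^{-\tau})$ with a nonzero integer vector of size $O(Q)$. So \eqref{approx} confines $\theta$ to $O(Q^2)$ arcs of length $O(Q^{-\tau})$. Taking $\tau\geq3/\sigma$ gives (ii).

A non-Diophantine $\theta$ lies, for every $\tau$, in these arcs for infinitely many integers $Q$. Such directions therefore have dimension at most $3/\tau$ for every $\tau$. If the centres are rational, the arcs are centred at rational slopes of height $O(Q)$, so $\tan\theta$ is rational, infinite or Liouville. This proves (i).

Finally, in (iii) the tile digit set given by Theorem \ref{tame} is itself an affine image of the set of centres (see \eqref{tstar} below). It therefore gives a projection of positive length. If there is none, the first case holds for every $\theta$.

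\subsection{Reduction to a Fourier estimate}

For a finite nonempty multiset $X\subset\rr$, the \textbf{diffraction measure} of $X$ is
$$d\nu(\xi)=\frac1{\#X}\Big|\sum_{x\in X}e(x\xi)\Big|^2d\xi .$$
Expanding the square and keeping the diagonal terms gives Salem's inequality:
\begin{equation}\label{salem}
\int V\,d\nu\geq\widehat V(0)\qquad\text{if }V\in L^1\text{ and }\widehat V\geq0 .
\end{equation}

\begin{proposition}\label{reduction}
Let $K\geq1$, let $s\geq1$ be an integer, and let $n\geq C(K+s)^2$. If $|E_n|\geq1/K$, there is a diffraction measure $\nu$ such that
\begin{equation}\label{local}
\nu(I)\lesssim K\quad\text{for every interval $I$ of length }1,
\end{equation}
\begin{equation}\label{killed}
\int_{1/2\leq|\xi|\leq L^s}|P|^2\,d\nu\lesssim K^3L^sn^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $M=\lfloor\sqrt n\rfloor$ and $\delta=1/M$. The sets $E_i$ decrease, so $|E_i|-|E_{i+M}|\leq\delta$ for some $i\leq n-M$. Put $\Omega=E_i$; then $|\Omega|\geq1/K$. For $1\leq j\leq M$, let $X_j$ be the multiset $D+LD+\dots+L^{j-1}D$, and let $F_j=\sum_{x\in X_j}\one_{\Omega+x}$. This function has integral $L^j|\Omega|$, and it is positive exactly on $L^jE_{i+j}\subset L^j\Omega$. Therefore
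\begin{equation}\label{neartile}
\int(F_j-1)_+\leq\delta L^j,\qquad\|F_j-\one_{L^j\Omega}\|_1\leq2\delta L^j.
\end{equation}
For $j=M$, taking Fourier transforms and rescaling gives
$$\Big|\widehat{\one_\Omega}(\xi)-\widehat{\one_\Omega}(L^{-M}\xi)\prod_{k=1}^M\phi(L^{-k}\xi)\Big|\leq2\delta .$$
Since $s\leq M/2$, we have $L^{s-M}\lesssim\delta$, and so
\begin{equation}\label{omegahat}
\widehat{\one_\Omega}(\xi)=|\Omega|P(\xi)+O(\delta)\qquad(|\xi|\leq L^s).
\end{equation}
By Plancherel's theorem and pigeonholing, we can fix $j\in[1,M]$ with
\begin{equation}\label{quiet}
\int_{L^{j-1}\leq|\xi|\leq L^{j+s}}|\widehat{\one_\Omega}|^2\,d\xi\leq(s+1)\delta .
\end{equation}

For $h\in\zz$, let $c_h$ be the number of points of $X_j$ in $[h,h+1)$, and let $G_h$ be the corresponding part of $F_j$. It is supported in an interval of length 2. If $c_h>4K$, then $\int(G_h-1)_+\geq c_h|\Omega|-2\geq c_h|\Omega|/2$. As $\sum_h(G_h-1)_+\leq(F_j-1)_+$, we get
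$$\sum_{h:\,c_h>4K}c_h|\Omega|\leq2\delta L^j.$$
Delete from $X_j$ the points in these intervals. Call the rest $X$, and let $\nu$ be its diffraction measure. Then $\#X\geq(1-2K\delta)L^j\geq L^j/2$.

Let $\chi=\one_{[0,1/2]}$. For any $\xi_0$ we have $\|\sum_{x\in X}e(x\xi_0)\chi(\cdot-x)\|_2^2\lesssim K\,\#X$. Since $|\widehat\chi|\gtrsim1$ on $[0,1]$, this proves \eqref{local}.

The function $F=\sum_{x\in X}\one_{\Omega+x}$ is at most $8K$, and $\|F-\one_{L^j\Omega}\|_1\leq4\delta L^j$. Thus $\|F-\one_{L^j\Omega}\|_2^2\lesssim K\delta L^j$. Together with \eqref{quiet}, this gives
$$\int_{1/2\leq|\xi|\leq L^s}|\widehat{\one_\Omega}|^2\,d\nu=\frac1{\#X}\int_{1/2\leq|\xi|\leq L^s}|\widehat F|^2\,d\xi\lesssim(K+s)\delta .$$
By \eqref{omegahat} and \eqref{local}, the left side of \eqref{killed} is $\lesssim K^2\big((K+s)\delta+\delta^2KL^s\big)$, which is enough.
\end{proof}

\section{The main argument}\label{main}

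In this section we prove Theorem \ref{general} and the first assertion of Theorem \ref{tame}. Put $\lambda(a)=(\log a)^4$ in the first case and $\lambda(a)=1$ in the second. We use two facts, whose proofs are postponed to Sections \ref{small} and \ref{gamma}.

\begin{lemma}\label{single}
Let $a\geq1$ and $0<\delta\leq cL^{-aL}$. For $1\leq R\leq L^a$, the set $\{|y|\leq R:|\phi(y)|\leq\delta\}$ is covered by $O(R)$ intervals of length $O(L^a\delta^{1/L})$.
\end{lemma}

\begin{proposition}\label{slv}
Fix $\epsilon>0$ and $B\geq1$. For every large integer $a$ there is a measurable set $\Gamma\subset[0,L^a]$, with $|\Gamma|\geq L^{(1-\epsilon)a}$, that has the following property. If $\xi\in\Gamma-\Gamma$ and
\begin{equation}\label{nodeep}
|\phi(L^{-k}\xi)|\geq L^{-Ba}\quad\text{for }1\leq k\leq a+4,
\end{equation}
then $|P(\xi)|\geq L^{-Ca\lambda(a)}$.
\end{proposition}

To such a set we attach the weight
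\begin{equation}\label{weight}
W=|\Gamma|^{-1}\one_\Gamma*\one_{-\Gamma}.
\end{equation}
It vanishes off $\Gamma-\Gamma$, and it satisfies $0\leq W\leq1$, $\widehat W\geq0$ and $\widehat W(0)=|\Gamma|$.

Fix an integer $\tau\geq1$. We claim that if $\epsilon\in(0,1/10)$ is small, $a$ is large, $n\geq L^{Ca\lambda(a)}$ and $|E_n|\geq L^{-\epsilon a}$, then there is an integer $q$ with
\begin{equation}\label{goal}
1\leq q\leq3L^a,\qquad\|qd\|\leq2L^{-\tau a}\quad(d\in D).
\end{equation}
To get \eqref{approx}, apply this with $a=\lfloor\log_L(Q/3)\rfloor$ and with $\lceil\tau\rceil+1$ in place of $\tau$, and then halve $\epsilon$.

\subsection{Salem's argument produces many peaks}

Put $m=\tau a$, $K=L^{\epsilon a}$ and $B=L(\tau+3)$. Take $\nu$ from Proposition \ref{reduction} with $s=m+a$, and take $\Gamma$ from Proposition \ref{slv}. Define
$$R(\eta)=\prod_{k=1}^m|\phi(L^{-k}\eta)|^2,\qquad V(\eta)=W(L^{-m}\eta)R(\eta).$$
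The exponential sum $R$ has nonnegative coefficients and constant term at least $L^{-m}$. Hence $\widehat V\geq0$ and $\widehat V(0)\geq|\Gamma|$. By \eqref{salem},
\begin{equation}\label{mass}
\int V\,d\nu\geq L^{(1-\epsilon)a}.
\end{equation}

Let $Z$ be the set of $\eta$ with $|\eta|\leq L^{m+a}$ for which $\xi=L^{-m}\eta$ violates \eqref{nodeep}. We have $|P(\eta)|^2=R(\eta)|P(L^{-m}\eta)|^2$, so $V\leq L^{2Ca\lambda(a)}|P|^2$ off $Z$. By \eqref{killed} and the size of $n$, the points outside $Z$ with $|\eta|\geq1/2$ contribute at most 1 to \eqref{mass}. The points with $|\eta|<1/2$ contribute $O(K)$. Thus
$$\int_ZR\,d\nu\geq\int_Z V\,d\nu\geq\tfrac12L^{(1-\epsilon)a}.$$

Apply Lemma \ref{single} to $y=L^{-m-k}\eta$, with $\delta=L^{-Ba}$, for each $k\leq a+4$. We get $O(L^{a-k}+1)$ intervals of length $O(L^{-m-2a})$ in $y$, hence of length at most 1 in $\eta$. So $Z$ meets only $O(L^a)$ of the intervals $[h,h+1)$, $h\in\zz$. By \eqref{local}, those on which $R\leq L^{-3\epsilon a}$ contribute $O(L^{(1-2\epsilon)a})$ in total, and each of the others contributes $O(K)$. It follows that there are $\gtrsim L^{(1-2\epsilon)a}$ points $\eta$, in distinct intervals $[h,h+1)$, with
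\begin{equation}\label{peak}
|\eta|\leq L^{m+a}+1,\qquad R(\eta)\geq L^{-3\epsilon a}.
\end{equation}

\subsection{Two peaks give a denominator}

Let $\eta$ satisfy \eqref{peak}. For $0\leq k\leq m$, let $w_k\in\zz^L$ be obtained by rounding each coordinate of $L^{-k}\eta D$ to a nearest integer. Put $c_k=w_{k-1}-Lw_k\in[-L,L]^L$. Then
\begin{equation}\label{carries}
w_0=L^mw_m+\sum_{k=1}^mL^{k-1}c_k .
\end{equation}
If $c_k\neq0$, then $\|L^{-k}\eta d\|\geq1/(2L)$ for some $d\in D$. Since $0\in D$, this gives $|\phi(L^{-k}\eta)|\leq1-c$ with $c=c(L)>0$. By \eqref{peak}, at most $J=C_L\epsilon a$ of the $c_k$ are nonzero. The number of possible sequences $(c_1,\dots,c_m)$ is therefore at most
$$(3m/J)^J(2L+1)^{LJ}\leq L^{a/2},$$
provided that $\epsilon$ is small in terms of $L$ and $\tau$.

Consequently four of our points share a sequence, and two of them satisfy $\eta-\eta'>2$. By \eqref{carries}, $(\eta-\eta')d$ is within distance 1 of $L^m\zz$ for every $d\in D$. For $d=1$ this says that $|\eta-\eta'-L^mq|\leq1$ for an integer $q$ with $1\leq q\leq3L^a$. Then $\|qd\|\leq2L^{-m}$ for all $d\in D$, which is \eqref{goal}.

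\section{Small values of exponential sums}\label{small}

\subsection{A single factor}

Let $F(y)=\sum_{j=1}^Nc_je(\omega_jy)$, where $2\leq N\leq L!$ and the frequencies $\omega_j\in[0,L]$ need not be distinct. Put $\|F\|_y=\max_{0\leq j<N}|F^{(j)}(y)|$. The estimates in this subsection are standard, but we need them uniformly in the frequencies.

The function $F$ is annihilated by $\prod_j(\partial-2\pi i\omega_j)$. So the vector $(F,\dots,F^{(N-1)})$ solves $u'=Au$ for a bounded matrix $A$ with eigenvalues $2\pi i\omega_j$. By Newton's interpolation formula,
$$e^{yA}=\sum_{k=0}^{N-1}\beta_k(y)\prod_{j\leq k}(A-2\pi i\omega_j),$$
where $\beta_k(y)$ is a $k$-th divided difference of $z\mapsto e^{yz}$ at imaginary nodes. Thus $|\beta_k(y)|\leq|y|^k/k!$, and
\begin{equation}\label{ode}
|F^{(N)}(y)|\lesssim\|F\|_y,\qquad\|F\|_{y'}\lesssim(1+|y-y'|)^{N-1}\|F\|_y .
\end{equation}

\begin{proof}[Proof of Lemma \ref{single}]
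Take $F=\phi$ and $N=L$. Since $\phi(0)=1$, \eqref{ode} gives $\|\phi\|_y\gtrsim L^{-aL}$ for $|y|\leq L^a$. Cut $[-R,R]$ into $O(R)$ intervals of small constant length. By \eqref{ode}, on each of them there are $j<L$ and $f\in\{\mathrm{Re}\,\phi,\mathrm{Im}\,\phi\}$ with $|f^{(j)}|\gtrsim L^{-aL}$ throughout. If $j=0$, the set $\{|f|\leq\delta\}$ is empty there. Otherwise it has at most $j+1$ components, by Rolle's theorem. Taking a $j$-th finite difference on a component of length $h$ gives $h^jL^{-aL}\lesssim\delta$. Hence $h\lesssim(L^{aL}\delta)^{1/L}$.
\end{proof}

\begin{lemma}\label{isolated}
There is $c_0=c_0(L)\in(0,1)$ with the following property. Suppose that $|F|\leq\delta$ at $N$ points of $[0,c_0]$ whose mutual distances are at least $\kappa$. If $|\omega_1-\omega_j|\geq\gamma$ for all $j\neq1$, then $|c_1|\gamma^{N-1}\lesssim\delta\kappa^{1-N}$.
\end{lemma}

\begin{proof}
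For $j<N$, the divided difference of $F$ at $j+1$ of the points is $O(\delta\kappa^{-j})$. It is also an average of values of $F^{(j)}/j!$ on $[0,c_0]$. By \eqref{ode} it therefore equals $F^{(j)}(0)/j!+O(c_0\|F\|_0)$. For small $c_0$ this gives $\|F\|_0\lesssim\delta\kappa^{1-N}$. Now apply $\prod_{j\neq1}(\partial-2\pi i\omega_j)$ to $F$ and evaluate at $0$.
\end{proof}

\subsection{Clusters of small factors}

The next lemma says that many very small factors at nearby scales determine the difference of two phases, up to a short list of possibilities. What matters is that the length of the list depends on the spread $g$ of the scales and not on the accuracy $G$.

\begin{lemma}\label{cluster}
There is $C_0=C_0(L)$ such that, for all integers $g\geq1$ and $G\geq C_0g$, there is a set $Y_{g,G}\subset\TT$ of at most $L^{C_0g}$ points with the following property. Let $2\leq r\leq L$, let $b_1,\dots,b_r$ be positive integers with sum $L$, and let $x\in\TT^r$. Suppose that
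\begin{equation}\label{clusterhyp}
\Big|\sum_{j=1}^rb_je(L^ux_j)\Big|\leq L^{-G}
\end{equation}
for $r!$ distinct integers $u\in[0,g]$. Then $\dist(x_j-x_{j'},Y_{g,G})\leq L^{-G/C_0}$ for some $j\neq j'$.
\end{lemma}

\begin{proof}
Put $\kappa=c_0L^{-g}$ and cover $[0,1]^r$ by $O(L^{rg})$ cubes $x^0+\kappa[0,1]^r$. There are $L^{O(g)}$ ways to choose $r$, the $b_j$, the values of $u$ and a cube. It suffices to find at most $r!$ points of $Y_{g,G}$ for each such choice. Fix one, and let $\Sigma$ be the set of $v\in[0,1]^r$ for which $x=x^0+\kappa v$ satisfies \eqref{clusterhyp} at the chosen values of $u$. We may assume that $\Sigma$ is nonempty.

Let $N=r!$ and $\gamma=L^{-G/(2N)}$. For $k\leq r$, call $(v^1,\dots,v^k)\in\Sigma^k$ \textbf{isolated} if
\begin{equation}\label{isol}
\Big|\sum_{j=1}^kv^j_j-\sum_{j=1}^kv^{\sigma(j)}_j\Big|\geq\gamma
\end{equation}
for every permutation $\sigma$ of $\{1,\dots,k\}$ other than the identity.

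We show that no $r$-tuple is isolated. Given $v^1,\dots,v^r\in\Sigma$, let
$$F(y)=\det\big(e(yv^i_j)\big)_{i,j=1}^r=\sum_\sigma\mathrm{sgn}(\sigma)\,e\Big(y\sum_jv_j^{\sigma(j)}\Big).$$
At $y=\kappa L^u$, the matrix sends the vector $(b_je(L^ux^0_j))_j$, whose entries have modulus at least 1, to a vector whose entries have modulus at most $L^{-G}$. By Cramer's rule, $|F(\kappa L^u)|\lesssim L^{-G}$. These $N$ points lie in $[0,c_0]$ and are $\kappa$-separated. If the tuple were isolated, Lemma \ref{isolated} would give
$$L^{-G/2}\leq\gamma^{N-1}\lesssim L^{-G+Ng},$$
which is false when $C_0$ is large.

Every 1-tuple is isolated. Take an isolated tuple $(v^1,\dots,v^k)$ with $k<r$ maximal. For any $v\in\Sigma$, the tuple $(v^1,\dots,v^k,v)$ violates \eqref{isol} for some $\sigma$. This $\sigma$ cannot fix $k+1$, so $\sigma(j)=k+1$ for some $j\leq k$. Then $v_{k+1}-v_j$ is within $\gamma$ of a number determined by $\sigma$ and $v^1,\dots,v^k$. Hence $x_{k+1}-x_j$ is within $\kappa\gamma\leq L^{-G/C_0}$ of one of at most $r!$ points.
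\end{proof}

\section{The construction of $\Gamma$}\label{gamma}

We now prove Proposition \ref{slv}. For $|\xi|\leq L^a$, the product of the factors of $|P(\xi)|$ with $k>a+4$ is bounded below, because $|\phi(y)|\geq1-2\pi|y|$. Only the first $a+4$ factors need attention.

\begin{lemma}\label{avoid}
Let $\rho>0$, and let $Y\subset\TT$ be a finite set with $\|y\|\geq10\rho$ for all $y\in Y$. Then there is a finite union of arcs $U\subset\TT$ such that $|U|\geq(16\,\#Y+1)^{-1}$ and no point of $U-U$ is within distance $\rho$ of $Y$.
\end{lemma}

\begin{proof}
Assume that $Y$ is nonempty. Divide $\TT$ into equal arcs of length between $\rho/2$ and $\rho$. Join arcs $I,I'$ when $\dist(I-I',Y\cup-Y)\leq\rho$. This graph has no loops, and its degrees are at most $16\,\#Y$. Choose an independent set greedily and let $U$ be its union.
\end{proof}

We combine such sets by the translation argument of \cite{BLV}. Given finitely many real numbers $\beta_i$ and sets $U_i\subset\TT$, let
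$$\Gamma=\{\xi\in[0,L^a]:\ \beta_i\xi\in U_i+\theta_i\text{ for all }i\}.$$
Averaging over the shifts $\theta_i\in\TT$, we can choose them so that
\begin{equation}\label{shifts}
|\Gamma|\geq L^a\prod_i|U_i|,\qquad\beta_i\xi\in U_i-U_i\ \text{ for all $i$ and all }\xi\in\Gamma-\Gamma .
\end{equation}

\subsection{Tame digit sets}\label{tamegamma}

We may assume that $\cA-\cA$ generates $\zz^l$. Indeed, passing to the lattice it generates replaces the zero set by its image under a homomorphism of tori, and this preserves tameness. Write $D=t\cdot\cA+t_0$. Then $|t|\lesssim1$ and $|\phi(\xi)|=|\phi_\cA(\xi t)|$.

The zero set of $\phi_\cA$ is a finite union of cosets $\mathcal C$. Each is given by finitely many equations $v\cdot x=\alpha$ with $v\in\zz^l$ and $\alpha\in\TT$. Call $\mathcal C$ \textbf{good} if all these $\alpha$ are annihilated by a power of $L$, and \textbf{bad} otherwise. We use the supremum metric on $\TT^l$. The {\L}ojasiewicz inequality \cite{Lo} bounds the modulus of a real-analytic function on a compact manifold from below by a constant times a power of the distance to its zero set. Hence
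\begin{equation}\label{loj}
\prod_{\mathcal C}\dist(x,\mathcal C)^{C}\lesssim|\phi_\cA(x)|\lesssim\min_{\mathcal C}\dist(x,\mathcal C).
\end{equation}
(If there are no zeros, there is nothing to prove.) Put $x_k=L^{-k}\xi t$, so that $x_{k-1}=Lx_k$.

For each bad coset, select an equation $v\cdot x=\alpha$ in which no power of $L$ annihilates $\alpha$. Let $H$ be a large integer. The set $Y=\{L^i\alpha:0\leq i<H\}$ does not contain $0$. Lemma \ref{avoid} gives $\rho>0$ and a set $U$ with $|U|\geq1/(17H)$. Use \eqref{shifts} to arrange that $v\cdot x_k\in U-U$ on $\Gamma-\Gamma$, for every bad coset and every multiple $k$ of $H$ in $[0,a+4]$. Then
$$|\Gamma|\geq L^a(17H)^{-C(a/H+1)}\geq L^{(1-\epsilon)a}$$
if $H$ is large in terms of $\epsilon$, and $a$ is large.

Let $k$ be one of these multiples and let $0\leq i<H$. If $\|v\cdot x_{k+i}-\alpha\|\leq\rho L^{-H}$, then $\|v\cdot x_k-L^i\alpha\|\leq\rho$, which we have excluded. Therefore
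\begin{equation}\label{badfar}
\dist(x_k,\mathcal C)\gtrsim1\qquad(\xi\in\Gamma-\Gamma,\ 1\leq k\leq a+4,\ \mathcal C\text{ bad}).
\end{equation}

Now let $\mathcal C$ be good, and put $g_k=-\log_L\dist(x_k,\mathcal C)$. Under \eqref{nodeep}, we have $g_k\lesssim a$ by \eqref{loj}. Since $0\notin\mathcal C$, one of its equations has $\alpha\neq0$ and $L^b\alpha=0$ for some integer $b\geq1$. Call $k$ large if $g_k\geq g_*$, where $g_*$ is a big constant. If $k$ is large and $b\leq i\leq g_k/2$, then $\|v\cdot x_{k-i}\|\lesssim L^{-g_k/2}$. So $v\cdot x_{k-i}$ is at distance at least $\|\alpha\|/2$ from $\alpha$, and $k-i$ is not large.

It follows that the intervals $[k-g_k/2,k]$, for large $k\leq a+4$, cover no point more than $b$ times. They lie in an interval of length $O(a)$. Hence $\sum_{k\leq a+4}g_k\lesssim a$. With \eqref{loj} and \eqref{badfar}, this gives $|P(\xi)|\geq L^{-Ca}$.

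\subsection{Arbitrary digit sets}

Let $s=a+4$. It is convenient to reverse the order of the scales and write
$$x^{(u)}=L^{u-s}\xi D\in\TT^L,\qquad\text{so that }x^{(u+1)}=Lx^{(u)}.$$
Call an integer $u\in[0,s)$ \textbf{$G$-deep} if $|\phi(L^{u-s}\xi)|\leq L^{-G}$.

\medskip
\noindent\textbf{Step 1: the set $\Gamma$.}
Let $\Lambda=\lceil C'(\log a)^2\rceil$, where $C'$ is a large constant. Call a pair $(g,G)$ of powers of 2 \textbf{admissible} if
$$g\geq\log a,\qquad H:=\Lambda g\leq G/(2C_0),\qquad G\leq Ba .$$
For such a pair, put $\rho=L^{-G/(2C_0)}$ and apply Lemma \ref{avoid} to
$$Y'=\{L^iy:\ y\in Y_{g,G},\ 0\leq i<H,\ \|L^iy\|\geq10\rho\}.$$
Since $\log H\lesssim g$, the resulting set has $|U|\geq L^{-Cg}$. Use \eqref{shifts} to arrange that, on $\Gamma-\Gamma$,
$$x^{(u)}_j-x^{(u)}_{j'}\in U-U\quad\text{for all $j\neq j'$ and all multiples $u$ of $H$ in }[0,s+H).$$
These are $O(s/H+1)$ conditions. They lower the bound on $\log_L|\Gamma|$ by $O((s+H)/\Lambda)=O(a/\Lambda)$. There are $O((\log a)^2)$ admissible pairs. If $C'$ is large, we can impose the conditions for all of them and still have $|\Gamma|\geq L^{(1-\epsilon)a}$.

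From now on $\xi\in\Gamma-\Gamma$. Let $(g,G)$ be admissible, let $0\leq u_0<s$, and suppose that some $r$ coordinates of $x^{(u_0)}$ satisfy the hypothesis of Lemma \ref{cluster}. We claim that two of these coordinates, $j\neq j'$, satisfy
\begin{equation}\label{merge}
\|x^{(u)}_j-x^{(u)}_{j'}\|\leq11\,L^{u-u_0-G/(2C_0)}\qquad\text{for all }u\geq u_0+\Lambda g.
\end{equation}
Take $j,j'$ and $y\in Y_{g,G}$ from that lemma. Choose $0\leq i<H$ so that $H$ divides $u_0+i$. At time $u_0+i$, the difference of the two coordinates lies in $U-U$, and it is within $L^{i-G/C_0}\leq\rho$ of $L^iy$. So $L^iy\notin Y'$, that is, $\|L^iy\|<10\rho$. The difference at that time is thus at most $11\rho$, and \eqref{merge} follows.

\medskip
\noindent\textbf{Step 2: counting deep scales.}
Let $C_1\geq16C_0$ be a power of 2. Let $G$ be a power of 2 with $G_*\leq G\leq Ba$, where $G_*$ is a large constant. Put $G_r=C_1^{r-L}G$ for $1\leq r\leq L$. A \textbf{window} is an interval of integers in $[0,s)$ of diameter at most $G_1/C_1$. It has \textbf{rank} $r$ if $\{1,\dots,L\}$ can be split into $r$ nonempty classes so that
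$$\|x_j^{(u)}-x^{(u)}_{j'}\|\leq L^{-G_r}$$
whenever $u$ is in the window and $j,j'$ are in the same class. Every window has rank $L$. Let $N_r$ be the largest number of $G$-deep integers in a window of rank $r$, or $0$ if there is no such window. Clearly $N_1=0$. We claim that
\begin{equation}\label{recursion}
N_r\leq N_{r-1}+O(\Lambda\log a)\qquad(2\leq r\leq L).
\end{equation}

Take a window of rank $r$ with $G$-deep integers $u_1<\dots<u_M$, where $M>N_{r-1}$. Put $M'=M-N_{r-1}$ and $\Delta_i=u_{M'}-u_i$. Let $j_1,\dots,j_r$ be representatives of the classes, and let $b_1,\dots,b_r$ be their sizes. For each $G$-deep $u$ in the window,
$$\Big|\sum_{k=1}^rb_ke(x^{(u)}_{j_k})\Big|\leq L^{1-G}+2\pi L^{1-G_r}\leq L^{-G_r/2}.$$

Let $i'=i+r!-1\leq M'$, and let $g$ be the least power of 2 that is at least $\max(u_{i'}-u_i,\log a)$. Suppose that $\Lambda g\leq\Delta_i$. Then $\Lambda g\leq G_1/C_1$, so $(g,G_r/2)$ is admissible. Apply \eqref{merge} with $u_0=u_i$. On the part of the window from $u_{M'}$ onwards, two representatives differ by at most
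$$11\,L^{G_1/C_1-G_r/(4C_0)}\leq11\,L^{-3G_{r-1}}.$$
Merging their classes shows that this part has rank $r-1$. But it contains $N_{r-1}+1$ deep integers, a contradiction. We conclude that
$$\Delta_i<\Lambda g\leq2\Lambda\max(u_{i'}-u_i,\log a).$$
So either $\Delta_i<2\Lambda\log a$, or $\Delta_{i'}\leq(1-\frac1{2\Lambda})\Delta_i$. The $\Delta_i$, $i\leq M'$, are distinct nonnegative integers, and $\Delta_1\leq s$. Hence $M'\lesssim\Lambda\log a$, which proves \eqref{recursion}.

\medskip
\noindent\textbf{Step 3: conclusion.}
By \eqref{recursion}, each window contains $O((\log a)^3)$ integers that are $G$-deep. Since $G\leq Ba$, we can cover $[0,s)$ by $O(a/G)$ windows. If \eqref{nodeep} holds, summing over the powers of 2 in $[G_*,Ba]$ gives
$$\sum_{k=1}^s\log_L\frac1{|\phi(L^{-k}\xi)|}\lesssim a+\sum_GG\cdot\frac aG(\log a)^3\lesssim a(\log a)^4 .$$
This completes the proof of Proposition \ref{slv}, and of Theorem \ref{general}.

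\section{The tiling property}\label{tiling}

It remains to prove the last assertion of Theorem \ref{tame}. We may take $\tau$ as large and $\epsilon$ as small as we wish. Let $q$ satisfy \eqref{approx}, and let $D^*\subset[0,q]$ be the list of integers nearest to the $qd$. We keep the notation of Section \ref{tamegamma}. Since $\cA-\cA$ generates $\zz^l$, there is $t^*\in\zz^l$ such that, for large $Q$,
\begin{equation}\label{tstar}
|qt-t^*|\lesssim Q^{-\tau},\qquad D^*\text{ is a translate of }t^*\cdot\cA .
\end{equation}
Assume that $D^*$ is not a tile digit set. We will contradict \eqref{killed}.

\subsection{A small frequency at which no factor vanishes}

There is an integer $m\geq1$ with $\phi_{D^*}(m/L^k)\neq0$ for all $k\geq1$. As $\phi_{D^*}=1$ on $\zz$, we may assume that $L\nmid m$. For each divisor $m'$ of $m$, the reduced denominator of $m'/L^k$ is then at least $2^k$.

The function $\phi_{D^*}$ vanishes at a fraction with reduced denominator $\sigma$ exactly when the $\sigma$-th cyclotomic polynomial divides $\sum_{d\in D^*}z^d$. If $\sigma$ divides a power of $L$, that cyclotomic polynomial has degree at least $\sigma/L$. Vanishing therefore requires $\sigma\leq Lq$.

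Let $k_1=\lceil\log_2(Lq)\rceil$ and $m_0=\gcd(m,L^{k_1})$. For $k\leq k_1$, the fractions $m_0/L^k$ and $m/L^k$ have the same denominator. For $k>k_1$, the denominator of $m_0/L^k$ exceeds $Lq$. Multiplying by an integer prime to $L$ changes no denominators. Thus $m_0\leq Q^{O(1)}$, and
\begin{equation}\label{nonzero}
\phi_\cA(L^{j-k}m_0M\,t^*)\neq0\qquad\text{for all }j,k\geq0\text{ and }\gcd(M,L)=1 .
\end{equation}

\subsection{The measure $\nu$ charges its multiples}

Let $s=\lceil C_2\log_LQ\rceil$, where $C_2=C_2(L)\geq1$ is such that $qm_0\leq L^{s/2}$. Assume that $\tau\geq C_2+1$. Fix $\epsilon_1\in(0,1)$ with $L^{5\epsilon_1}\leq1+1/(2L^2)$, and assume that $\epsilon\leq\epsilon_1$. Take $\nu$ from Proposition \ref{reduction} with $K=Q^\epsilon\leq L^{\epsilon_1s}$. Take $\Gamma\subset[0,L^s]$ from Section \ref{tamegamma} with parameter $\epsilon_1$, and let $W$ be as in \eqref{weight}.

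Let $\chi(\xi)=(1-|\xi|/c_1)_+$, where $c_1<1/2$ is a small constant. Note that $\widehat\chi\geq0$. For integers $h\geq1$, put
$$A(h)=h\int W(\xi)\sum_{M\in\zz}\chi(\xi-qhM)\,d\nu(\xi).$$
By Poisson summation,
$$A(h)=\frac1q\sum_{y\in(qh)^{-1}\zz}\widehat\chi(y)\int W(\xi)e(y\xi)\,d\nu(\xi).$$
Every term is nonnegative, because $\widehat W\geq0$. So $A(h)\leq A(h')$ whenever $h$ divides $h'$. The term $y=0$, together with \eqref{salem} and \eqref{local}, gives
$$L^{(1-\epsilon_1)s}/q\lesssim A(h)\lesssim KL^s/q\qquad\text{if }qh\leq L^s.$$
These bounds apply to $h=L^jm_0$ for $0\leq j\leq\lfloor s/2\rfloor$, and their ratio is $O(L^{2\epsilon_1s})$. For large $Q$, one of these $h$ therefore satisfies
$$A(Lh)\leq L^{5\epsilon_1}A(h)\leq\Big(1+\frac1{2L^2}\Big)A(h).$$
Fix it. For every divisor $b$ of $L$, $A(bh)$ lies between $A(h)$ and $A(Lh)$. Writing $\mu$ for the M\"obius function, we obtain
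$$h\int W(\xi)\sum_{\gcd(M,L)=1}\chi(\xi-qhM)\,d\nu=\sum_{b|L}\frac{\mu(b)}bA(bh)\geq\frac{A(h)}{2L},$$
since $\sum_{b|L}\mu(b)/b\geq1/L$.

Let $\Xi$ be the set of $\xi\in\Gamma-\Gamma$ that lie within $c_1$ of some $qhM$ with $\gcd(M,L)=1$. We have shown that
\begin{equation}\label{ximass}
\nu(\Xi)\gtrsim L^{-s},\qquad\Xi\subset\{1/2\leq|\xi|\leq L^s\}.
\end{equation}

\subsection{End of the proof}

Let $\xi\in\Xi$ and $1\leq k\leq s+4$. By \eqref{nonzero}, the point $y_k=L^{-k}hMt^*$ lies in none of the cosets $\mathcal C$. If $\mathcal C$ is good, $y_k$ fails one of its equations by a nonzero multiple of $L^{-k-b}$, with $b$ bounded. So $\dist(y_k,\mathcal C)\gtrsim L^{-k}$. On the other hand, \eqref{tstar} gives
$$|x_k-y_k|\lesssim(c_1+L^sQ^{-\tau})L^{-k}\lesssim(c_1+Q^{-1})L^{-k}.$$
If $c_1$ is small and $Q$ is large, it follows that $\dist(x_k,\mathcal C)\gtrsim L^{-k}$ for every good $\mathcal C$. The bad cosets are covered by \eqref{badfar}.

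By \eqref{loj}, condition \eqref{nodeep} holds with $a=s$ and a constant $B$. Hence $|P|\geq L^{-Cs}$ on $\Xi$. Now \eqref{ximass} and \eqref{killed} give
$$L^{-(2C+1)s}\lesssim K^3L^sn^{-1/2}.$$
This is false when $n$ exceeds a large enough power of $Q$. Theorem \ref{tame} is proved.

\medskip
\noindent\textbf{Example.} Let $\cA=\{0,3,4,8,9\}^2$ and $L=25$. The polynomial $1+z^3+z^4+z^8+z^9$ does not vanish at a fifth root of unity, since its exponents are not distinct modulo 5. It does not vanish at a root of unity of order $5^k$ with $k\geq2$, since its degree is less than 20. So $\phi_\cA(t^*/25^k)\neq0$ for all $t^*\in\zz^2$ and $k\geq1$, and no list $t^*\cdot\cA$ is a tile digit set. Theorem \ref{tame} gives $\sup_\theta|\proj_\theta S_n|\lesssim n^{-c}$ for this set.

\begin{thebibliography}{99}

\bibitem{BaV} M. Bateman, A. Volberg, \emph{An estimate from below for the Buffon needle probability of the four-corner Cantor set}, Math. Res. Lett. 17 (2010).

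\bibitem{BP} E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem{BLV} M. Bond, I. {\L}aba, A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. 136 (2014); arXiv:1109.1031.

\bibitem{BV} M. Bond, A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. 61 (2012).

\bibitem{H} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

\bibitem{JMMR} K. Jia, L. Mangiapanello, C. Marshall, V. Risner, \emph{Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets}, arXiv:2610.22908.

\bibitem{K} R. Kenyon, \emph{Projecting the one-dimensional Sierpinski gasket}, Israel J. Math. 97 (1997).

\bibitem{LM} I. {\L}aba, C. Marshall, \emph{Vanishing sums of roots of unity and the Favard length of self-similar product sets}, arXiv:2202.07555.

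\bibitem{LZ} I. {\L}aba, K. Zhai, \emph{The Favard length of product Cantor sets}, Bull. London Math. Soc. 42 (2010).

\bibitem{LW} J. C. Lagarias, Y. Wang, \emph{Tiling the line with translates of one tile}, Invent. Math. 124 (1996).

\bibitem{LLR} C.-K. Lai, K.-S. Lau, H. Rao, \emph{Spectral structure of digit sets of self-similar tiles on $\rr^1$}, arXiv:1110.6398.

\bibitem{Lo} S. {\L}ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia Math. 18 (1959).

\bibitem{Mar} C. Marshall, \emph{Improved power laws for the Favard length problem in all dimensions}, arXiv:2509.02882.

\bibitem{MU} C. Marshall, I. Uriarte-Tuero, \emph{The Favard length of the four-corner Cantor set}, arXiv:2612.32861.

\bibitem{Mat} P. Mattila, \emph{Orthogonal projections, Riesz capacities, and Minkowski content}, Indiana Univ. Math. J. 39 (1990).

\bibitem{NPV} F. Nazarov, Y. Peres, A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz 22 (2010).

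\bibitem{PSS} Y. Peres, W. Schlag, B. Solomyak, \emph{Sixty years of Bernoulli convolutions}, in Fractal Geometry and Stochastics II, Birkh\"auser, 2000.

\bibitem{PS} Y. Peres, B. Solomyak, \emph{How likely is Buffon's needle to fall near a planar Cantor set?}, Pacific J. Math. 204 (2002).

\end{thebibliography}

\end{document}
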